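\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\usepackage{booktabs}

\newtheorem{example}[theorem]{Example}

\newcommand{\mypar}[1]{{\bf #1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\PT}{\mathcal{P}}
\newcommand{\DFT}{\textnormal{DFT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dg}{\operatorname{deg}_y}
\newcommand{\eps}{\varepsilon}

\title{Polynomial Transforms in $O(n\log^{5/4+\delta} n)$ Operations
Based on Towers of Subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{polynomial transform} maps the coefficients of a polynomial in
a basis $b$ to its values on a list $\alpha$ of $n$ complex points. For
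a general basis of orthogonal polynomials and general points, the known
exact algorithms cost about as much as $\log n$ discrete Fourier
transforms (DFTs) of size $n$. We show that the cost of the DFT needs
to be paid only under a square root. If DFTs of size up to $2n$ cost
$\kappa$ operations per entry, then every polynomial transform whose
basis satisfies a recurrence of bounded order costs
$O(n\log n\cdot\sqrt{\kappa}\log\kappa)$ operations, and so does its
inverse. The points and the recurrence are arbitrary and fixed in
advance. With the recent DFT circuits of size $n(\log n)^{1/2+o(1)}$,
this gives $O(n\log^{5/4+\delta}n)$ operations for every $\delta>0$,
whereas the earlier methods give the exponent $3/2$. The proof lifts a
product tree to a tower of subalgebras generated by the iterates of
$y\mapsto(y^2-y)/\eps$. In this tower, carries can be postponed for many
levels, and extrapolation is a local operation modulo a power of $\eps$.
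\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{POLYNOMIAL TRANSFORMS BASED ON TOWERS OF SUBALGEBRAS}{POLYNOMIAL TRANSFORMS BASED ON TOWERS OF SUBALGEBRAS}

\section{Introduction}

\subsection{Polynomial transforms}

Fix a basis $b=\{p_0(x),\dots,p_{n-1}(x)\}$ of the complex polynomials
of degree below $n$ and distinct points
$\alpha=\{\alpha_0,\dots,\alpha_{n-1}\}\subset\C$. The associated
\emph{polynomial transform} is the matrix
\begin{equation}
\label{eq:PT}
\PT_{b,\alpha}=\big[p_\ell(\alpha_k)\big]_{0\le k,\ell<n}.
\end{equation}
Monomials and roots of unity give the discrete Fourier transform
$\DFT_n$. Monomials and general points give multipoint evaluation.
Orthogonal polynomials give the discrete cosine, Legendre, Hermite, and
Laguerre transforms, and many others.

Sandryhaila, Kova\v{c}evi\'c, and P\"uschel~\cite{SKP} showed how a
subalgebra of $\C[x]/p(x)$, where $p(x)=\prod_k(x-\alpha_k)$, yields a
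factorization of $\PT_{b,\alpha}$. They obtained new $O(n\log n)$
algorithms for two trigonometric transforms. They ended by asking
whether the $O(n\log^2n)$ bound of~\cite{DHR,PST} for orthogonal
polynomials can be improved, either for some families or for all of
them. The difficulty is that a general list $\alpha$ has no symmetry,
so no useful subalgebra is in sight.

In this paper we improve the bound for all families and all points at
once. Suppose that $\DFT_M$ can be computed with $\kappa M$ operations
for every power of two $M\le2n$, where $\kappa\ge2$. The algorithms
of~\cite{DHR,PST} then cost $O(n\log n\cdot\kappa)$. Our main result,
Theorem~\ref{thm:main}, lowers this to
\begin{equation}
\label{eq:intro}
O\big(n\log n\cdot\sqrt{\kappa}\,\log\kappa\big).
\end{equation}
The bound holds for every basis that satisfies a recurrence of bounded
order, for every $\alpha$, and for the inverse transform.
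Table~\ref{tab:bounds} shows what it gives for two choices of the DFT
algorithm.

\begin{table}[ht]
\centering
{\footnotesize
\begin{tabular}{@{}llll@{}}
\toprule
DFT algorithm & $\kappa$ & Earlier methods & This paper\\
\midrule
Cooley--Tukey~\cite{CT} & $\log n$ & $n\log^2n$ &
$n\log^{3/2}n\,\log\log n$\\[2pt]
OpenAI~\cite{OAI-exp} & $\log^{1/2+\delta}n$ & $n\log^{3/2+\delta}n$ &
$n\log^{5/4+\delta}n$\\
\bottomrule
\end{tabular}}
\caption{Order of the cost of a general orthogonal polynomial transform
at arbitrary points. Here $\delta>0$ is arbitrary. The third column
disregards savings of a factor $\log\log n$, as in~\cite{vdH}.}
\label{tab:bounds}
\end{table}

We count exact complex operations, and constants that depend only on $b$
and $\alpha$ are precomputed. We make no claim about numerical
stability. We also do not reach $O(n\log n)$. In the exponent of the
logarithm, we close half of the distance from the best previous bound to
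that goal.

The method keeps the idea of~\cite{SKP} that fast algorithms come from
subalgebras, but it looks for them outside $\C[x]/p(x)$. We write the
signal as the image of an element of a larger algebra $\T$, which
contains a tower of subalgebras of index two and does not depend on $b$
or $\alpha$. The redundancy of this representation lets us run $t$
levels of the usual divide-and-conquer algorithm between two rounds of
long DFTs. These $t$ levels cost $O(\kappa+t^2\log^2t)$ operations per
entry instead of $O(\kappa t)$, and balancing the two terms
gives~\eqref{eq:intro}.

\subsection{Related Work}

Fast multipoint evaluation by product trees goes back to the 1970s;
see Borodin and Moenck~\cite{BM}, and see~\cite{BLS} for the transposed
form that we use. Driscoll, Healy, and Rockmore~\cite{DHR} and Potts,
Steidl, and Tasche~\cite{PST} treated three-term recurrences. Bostan,
Salvy, and Schost~\cite{BSS-orth} gave the inverse base change, and De
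Sa et al.~\cite{DeSa} treated longer recurrences. All of these
algorithms run through a tree with $\log n$ levels and perform
polynomial products of total size $\Theta(n)$ on each level. For fixed
points, van der Hoeven~\cite{vdH} saved a factor $\log\log n$ by using
a tree of large arity and sharing DFTs among the children of a node.
This is the closest earlier idea to ours. In his method, merging $t$
binary levels incurs an overhead exponential in $t$. In ours the
overhead is nearly quadratic.

For the classical orthogonal families, the base change to monomials
costs only a bounded number of polynomial products~\cite{BSS-comp}.
Evaluation at the zeros of these polynomials, as in the discrete
Laguerre transform~\cite{MA}, has still relied on general multipoint
evaluation.

The cost of the DFT itself fell in 2026. OpenAI obtained an algorithm
with a small power saving over $n\log n$~\cite{OAI-power}, whose
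exponent was then improved by several authors (see~\cite{YL}), and later
obtained circuits of size $n(\log n)^{1/2+o(1)}$~\cite{OAI-exp}.
Inserting these circuits into a product tree gives
$n(\log n)^{3/2+o(1)}$ operations for a polynomial transform. To our
knowledge this was the best bound available. In the other direction,
Shoup and Smolensky~\cite{SS} proved that, for suitable points, circuits
of polylogarithmic depth for multipoint evaluation need
$\Omega(n\log n/\log\log n)$ operations.

Approximate transforms can be computed faster, by the fast multipole
method and its relatives~\cite{GR,DGR,Tygert,Pan}. Their cost grows with
the required accuracy, so they do not yield exact algorithms.

Our construction borrows three ideas. Cutting a polynomial into digits
and delaying the carries is classical~\cite{Nussbaumer}; reserving room
for $t$ products before an expensive refresh resembles leveled
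homomorphic encryption~\cite{BGV}. Bases built from the iterates of a
low-degree map appear in the additive and elliptic
FFTs~\cite{Cantor,LCH,ECFFT}. Finally, our local extrapolation is an
$\eps$-adic counterpart of the local expansions of the multipole
method~\cite{GR,DGR}. It leads to an exact algorithm because a degree
bound shows that a finite $\eps$-adic precision determines the output.

\section{Polynomial transforms and product trees}
\label{sec:trees}

In this section we fix the cost measure and recall how polynomial
transforms reduce to product trees. The reduction is
known~\cite{BLS,DHR,BSS-orth}; we include the proof in the form that we
need. Logarithms are to base two.

\subsection{Cost}

A \emph{linear circuit} is a sequence of gates. Each gate computes
$cu+c'u'$ from two inputs or earlier gates $u,u'$, with constants
$c,c'\in\C$. For a matrix $P$, we write $\cost(P)$ for the least number
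of gates in a circuit that multiplies by $P$. Polynomials are
represented by their monomial coefficients unless we say otherwise. We
use three standard facts.
\begin{enumerate}
\item For $N\ge2$, multiplying a polynomial of degree $O(N)$ by a fixed
one of degree $O(N)$ costs $O(N\log N)$, by the Cooley--Tukey
FFT~\cite{CT}.
\item $\cost(\DFT_M^{-1})\le\cost(\DFT_M)+M$, since the two matrices
differ by a permutation and a scalar.
\item If $P$ is an $n\times n$ matrix, then
$\cost(P^T)=O(\cost(P)+n)$. This is the transposition
principle~\cite[Theorem~13.20]{BCS}.
\end{enumerate}

\subsection{Bases of bounded width}

The following notion is a variant of the recurrence width
of~\cite{DeSa}.

\begin{definition}[Width]
A list $b=\{p_0,\dots,p_{n-1}\}$ has \emph{width} $w$ if
\begin{equation}
\label{eq:width}
p_\ell(x)=u_\ell\,S_{\ell-1}(x)\cdots S_1(x)S_0(x)\,s,\qquad 0\le\ell<n,
\end{equation}
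for some row vectors $u_\ell\in\C^w$, a column vector $s\in\C^w$, and
$w\times w$ matrices $S_\ell(x)$ whose entries have degree at most one.
\end{definition}

\begin{example}
\label{ex:recurrence}
\end{example}
We say that $b$ satisfies a \emph{recurrence of order} $w$ if $p_0$ is a
nonzero constant and
\begin{equation}
\label{eq:recurrence}
x\,p_\ell(x)=\sum_{j=\ell-w+1}^{\ell+1}h_{\ell,j}\,p_j(x),
\qquad h_{\ell,\ell+1}\ne0,\qquad 0\le\ell\le n-2,
\end{equation}
where $p_j=0$ for $j<0$. Such a list is a basis. It has width $w$,
because $(p_{\ell+1},\dots,p_{\ell-w+2})^T$ arises from
$(p_\ell,\dots,p_{\ell-w+1})^T$ by a matrix of degree one. Monomial and
Newton bases have order $1$. Polynomials orthogonal on the real line
have order $2$. Polynomials orthogonal on the unit circle have width
$2$, by the Szeg\H{o} recursion for a polynomial and its reciprocal.

\subsection{Product trees}

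\begin{definition}[Product tree]
A \emph{product tree} of height $L$ and width $w$ is a complete binary
tree of height $L$ in which every non-root node $v$ of height $h$
carries a fixed matrix $A_v\in\C[x]^{w\times w}$ of degree at most
$2^h$. Its inputs are row vectors $N_v\in\C^w$ at the leaves. A node $v$
with children $v',v''$ has the value
\begin{equation}
\label{eq:tree}
N_v=N_{v'}A_{v'}+N_{v''}A_{v''}.
\end{equation}
The output is the value of the root.
\end{definition}

By induction, $\deg N_v<2^h$ at height $h$. A product tree is thus a
linear map on $\C^{w2^L}$.

Let $B_b$ be the matrix whose $\ell$-th column holds the monomial
coefficients of $p_\ell$, and let $V_\alpha=[\alpha_k^\ell]_{k,\ell}$ be
the Vandermonde matrix. Then
\begin{equation}
\label{eq:VB}
\PT_{b,\alpha}=V_\alpha B_b.
\end{equation}

\begin{lemma}
\label{lem:reduction}
Let $n\ge2$ and $L=\lceil\log n\rceil$. Suppose that every product tree
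of height $L$ and width at most $w$ costs at most $\tau$. If $b$ has
width $w$, then each of $B_b$, $V_\alpha$, and $V_\alpha^{-1}$ costs
$O(\tau+wn+n\log n)$.
\end{lemma}
\begin{proof}
Let $c\in\C^n$ be the input, and pad it with zeros to length $2^L$.

For $B_b$, set the undefined $u_\ell$ and $S_\ell$ to zero. For a node
whose leaves form the interval $I=[i,i+2^h)$, let
$$
N_I=\sum_{\ell\in I}c_\ell\,u_\ell\,S_{\ell-1}\cdots S_i .
$$
If $I'$ and $I''$ are the lower and upper halves of $I$, then
$N_I=N_{I'}+N_{I''}\,S_{i+2^{h-1}-1}\cdots S_i$. This is a product tree
with inputs $c_\ell u_\ell$, and its output times $s$ equals
$\sum_\ell c_\ell p_\ell$.

Next, let $g_0,\dots,g_{n-1}$ have degree at most one, and let $g_k=1$
for $k\ge n$. Take for $A_v$ the product of the $g_k$ over the leaves
below the sibling of $v$. This product tree of width $1$ computes
\begin{equation}
\label{eq:lincomb}
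\sum_k c_k\prod_{j\ne k}g_j(x).
\end{equation}
For $g_k=x-\alpha_k$, and with $c_k$ replaced by
$c_k/\prod_{j\ne k}(\alpha_k-\alpha_j)$, this is Lagrange's formula for $V_\alpha^{-1}c$. For
$g_k=1-\alpha_kx$, multiply~\eqref{eq:lincomb} by the fixed power series
$1/\prod_jg_j$ modulo $x^n$. The result is
$\sum_kc_k/(1-\alpha_kx)\bmod x^n$, whose coefficient vector is
$V_\alpha^Tc$. Transposition gives the bound for $V_\alpha$.
\end{proof}

\section{A tower of subalgebras and its structure}
\label{sec:tower}

In this section we construct the algebra in which product trees will be
evaluated, and we show that $\C[x]$ is covered by its elements with
short coefficients.

\subsection{Definition}

Let $\eps$ and $y$ be indeterminates. In $\C[\eps,\eps^{-1}][y]$, define
$y_0=y$ and $y_{i+1}=(y_i^2-y_i)/\eps$, so that
\begin{equation}
\label{eq:relation}
y_i^2=y_i+\eps\,y_{i+1},\qquad i\ge0.
\end{equation}
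Let $\T$ be the $\C[\eps]$-algebra generated by all the $y_i$. For an
integer $e\ge0$ with binary digits $e_i$, we write
$$
y^{[e]}=\prod_i y_i^{e_i},\qquad |e|=\sum_ie_i .
$$

\subsection{Structure}

\begin{theorem}
\label{thm:basis}
The elements $y^{[e]}$, $e\ge0$, form a basis of $\T$ over $\C[\eps]$,
and~\eqref{eq:relation} is a complete set of relations for $\T$.
Moreover, $y^{[e]}y^{[e']}$ is a $\C$-linear combination of terms
$\eps^jy^{[k]}$ with
\begin{equation}
\label{eq:product}
k\le e+e'\qquad\text{and}\qquad j+|k|\le|e|+|e'|.
\end{equation}
\end{theorem}
\begin{proof}
Consider a monomial $\eps^j\prod_iy_i^{a_i}$ with some $a_i\ge2$.
Relation~\eqref{eq:relation} rewrites it as a sum of two monomials. In
both, $\sum_ia_i$ has dropped by one, while neither $\sum_ia_i2^i$ nor
$j+\sum_ia_i$ has increased. So the rewriting terminates, and it yields
a combination of terms $\eps^jy^{[k]}$ that obeys~\eqref{eq:product}.

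Since only~\eqref{eq:relation} was used, the $y^{[e]}$ span the
commutative $\C[\eps]$-algebra presented by these relations. Their
images in $\T$ are linearly independent, because $y^{[e]}$ has degree
exactly $e$ in $y$. Hence that algebra is $\T$, and the $y^{[e]}$ form a
basis.
\end{proof}

For a commutative $\C[\eps]$-algebra $\D$, let
$\T_\D=\D\otimes_{\C[\eps]}\T$. It has the basis $y^{[e]}$ and the
presentation~\eqref{eq:relation} over $\D$. For
$f=\sum_ec_ey^{[e]}\in\T_\D$, let $\dg f$ be the largest $e$ with
$c_e\ne0$, and let $\dg 0=-\infty$. By~\eqref{eq:product},
\begin{equation}
\label{eq:degree}
\dg(fg)\le\dg f+\dg g.
\end{equation}
The shift $\sigma:y_i\mapsto y_{i+1}$ is an injective endomorphism of
$\T_\D$, and
\begin{equation}
\label{eq:induction}
\T_\D=\sigma(\T_\D)\oplus y_0\,\sigma(\T_\D).
\end{equation}
In the language of~\cite{SKP}, each algebra in the tower
$\T_\D\ge\sigma(\T_\D)\ge\sigma^2(\T_\D)\ge\cdots$ is induced from the
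next one, with a transversal of two elements.

\subsection{Lifting polynomials}
\label{sec:lifting}

Fix integers $a\ge2$ and $M\ge1$. We make $\C[x]$ a $\C[\eps]$-algebra
by setting
$$
\eps=x^M-1 .
$$
Define the \emph{weight} of $f=\sum_ec_e(x)y^{[e]}\in\T_{\C[x]}$ as
$$
\wt f=\max_e\Big(\frac{\deg c_e}{M}+|e|\Big).
$$
Since $\eps$ has degree $M$ in $x$, the second inequality
in~\eqref{eq:product} gives
\begin{equation}
\label{eq:weight}
\wt(fg)\le\wt f+\wt g.
\end{equation}
The degree and the weight of a vector or a matrix are the maxima over
its entries.

Let $\pi:\T_{\C[x]}\to\C(x)$ be the homomorphism of $\C[x]$-algebras
that substitutes $\eps^{a+1}$ for $y$, and write $Y_i=\pi(y_i)$. We call
$f$ a \emph{lift} of $\pi(f)$.

\begin{theorem}
\label{thm:lift}
\begin{enumerate}
\item For $0\le i<a$, $Y_i$ is a monic polynomial in $\eps$ of degree
$2^ia+1$. Hence, for $e<2^a$, $\pi(y^{[e]})$ is a monic polynomial in
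$x$ of degree $M(ae+|e|)$.
\item Let $E<2^a$. Every $A\in\C[x]$ with $\deg A\le aME$ has a lift
$\widetilde A$ with $\dg\widetilde A\le E$ and $\wt\widetilde A\le3a$.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $Y_0=\eps^{a+1}$ and $Y_{i+1}=Y_i(Y_i-1)/\eps$. By induction,
for $i<a$, $Y_i$ is a monic polynomial in $\eps$ that is divisible by
$\eps^{a+1-i}$ and has degree $2^ia+1$. This proves the first claim.

For the second, put $d_e=M(ae+|e|)$. Then $d_0=0$ and
$d_{e+1}\le d_e+(a+1)M$. If $A\ne0$ has degree $D$, choose the largest
$e$ with $d_e\le D$. It satisfies $e\le D/(aM)\le E$ and
$D-d_e<(a+1)M$. Subtracting a scalar multiple of
$\pi(x^{D-d_e}y^{[e]})$ lowers the degree of $A$. Repeating this step
produces a lift whose terms $x^jy^{[e]}$ have $e\le E<2^a$ and
$j<(a+1)M$. Each has weight less than $(a+1)+a\le3a$.
\end{proof}

The weight bound does not depend on the degree of $A$. Consequently, a
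product of $t$ lifted polynomials has weight at most $3at$, however
large their degrees are.

\section{Evaluation and extrapolation in the tower}
\label{sec:evaluation}

Throughout this section, $r=2^u$ with $u\ge1$, and
$$
\R=\C[\eps]/\eps^r .
$$
An \emph{$\R$-operation} is the addition of two elements of $\R$ or the
multiplication by a fixed element of $\R$. It costs $O(ru)$ gates. We
define sample points for $\T_\R$ and show that the samples of an element
can be extended at a cost per sample that does not depend on its degree.

\subsection{Sample points}

Let $\beta_0(z)=(1-\sqrt{1+4z})/2=-z+z^2-\cdots$ and
$\beta_1(z)=1-\beta_0(z)$. These are the two power series that solve
$\beta^2-\beta=z$. Since $\eps$ is nilpotent in $\R$, the series
$\beta_c(\eps y_0)$ is a finite sum in $\T_\R$. For $c\in\{0,1\}$, the
assignment
$$
\iota_c:\quad y_0\mapsto\beta_c(\eps y_0),\qquad
y_{i+1}\mapsto y_i\quad(i\ge0)
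$$
respects~\eqref{eq:relation}. So it defines an endomorphism of the
$\R$-algebra $\T_\R$, and $\iota_c\circ\sigma$ is the identity.

Let $\ev_0:\T_\R\to\R$ be the homomorphism that sends every $y_i$ to
zero. For $k=\sum_{i<s}k_i2^i$ with $k_i\in\{0,1\}$, define the
homomorphism
$$
\ev_k=\ev_0\circ\iota_{k_{s-1}}\circ\dots\circ\iota_{k_0}.
$$
Because $\ev_0\circ\iota_0=\ev_0$, this does not depend on the choice of
$s$. We call $\ev_k(f)$ the $k$-th \emph{sample} of $f$.

\begin{example}
\label{ex:points}
\end{example}
For $r=2$, the first four samples of $y$ are $0$, $1$, $-\eps$, and
$1+\eps$. In general, the samples of $y$ form nested clusters. The
lowest binary digit of $k$ selects the coarsest cluster, and each
further digit acts at a scale that is finer by a factor $\eps$.

\begin{lemma}
\label{lem:fft}
The matrix $\PT_s=[\ev_k(y^{[e]})]_{0\le k,e<2^s}$ is invertible over
$\R$. Both $\PT_s$ and $\PT_s^{-1}$ can be applied with $O(s2^s)$
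$\R$-operations.
\end{lemma}
\begin{proof}
We have $\PT_0=(1)$. Let $s\ge1$ and $\dg f<2^s$.
By~\eqref{eq:induction}, $f=\sigma(g_0)+y_0\sigma(g_1)$, where $g_0$ and
$g_1$ have degree below $2^{s-1}$ and collect the even and the odd
coefficients of $f$. Since $\ev_{c+2k}=\ev_k\circ\iota_c$,
$$
\begin{pmatrix}\ev_{2k}(f)\\ \ev_{2k+1}(f)\end{pmatrix}
=
\begin{pmatrix}1&\beta_0(z_k)\\ 1&\beta_1(z_k)\end{pmatrix}
\begin{pmatrix}\ev_k(g_0)\\ \ev_k(g_1)\end{pmatrix},
\qquad z_k=\eps\,\ev_k(y_0).
$$
The determinant $1-2\beta_0(z_k)$ is congruent to $1$ modulo $\eps$, so
it is a unit. Thus, up to permutations, $\PT_s$ is the product of a
direct sum of $2^{s-1}$ invertible $2\times2$ matrices and
$\PT_{s-1}\oplus\PT_{s-1}$. The claims follow by induction.
\end{proof}

This is a Cooley--Tukey type factorization in the sense of~\cite{SKP},
with $\R$ in place of $\C$.

\subsection{Local extrapolation}

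Lemma~\ref{lem:fft} would double the number of samples at a cost of
$O(s)$ operations per sample. The next theorem replaces $s$ by
$u=\log r$, provided that we start with twice as many samples as are
needed to determine the element.

\begin{theorem}
\label{thm:extrapolation}
For every $s\ge0$, there is a circuit of $O(u2^s)$ $\R$-operations that
maps $(\ev_k(f))_{k<2^{s+1}}$ to $(\ev_k(f))_{k<2^{s+2}}$ for all
$f\in\T_\R$ with $\dg f<2^s$.
\end{theorem}
\begin{proof}
If $s\le u$, apply $\PT_{s+1}^{-1}$, pad with zeros, and apply
$\PT_{s+2}$. Now let $s>u$ and $i=s-u$. For $c<2^i$ with binary digits
$c_0,\dots,c_{i-1}$, put
$$
\iota^{(c)}=\iota_{c_{i-1}}\circ\dots\circ\iota_{c_0},\qquad
g_c=\iota^{(c)}(f).
$$
By the definition of the samples,
\begin{equation}
\label{eq:cluster}
\ev_{c+2^ik}(f)=\ev_k(g_c)\qquad\text{for all }k\ge0.
\end{equation}

We claim that $\dg g_c<2^{u+1}$. Let $\Zs$ be the $\R$-subalgebra of
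$\T_\R$ generated by $\eps y_0$. It is spanned by the powers
$(\eps y_0)^j$ with $j<r$, so its elements have degree below $r$
by~\eqref{eq:degree}. Both $\iota_0$ and $\iota_1$ send $y_0$ into
$\Zs$, and therefore both map $\Zs$ into itself. For $j<i$, the first
$j$ factors of $\iota^{(c)}$ send $y_j$ to $y_0$, and at least one more
factor follows. Hence $\iota^{(c)}(y_j)\in\Zs$ for $j<i$. On the other
hand, $\iota^{(c)}(y_{i+j})=y_j$ for $j\ge0$. Write $e<2^s$ as
$e'+2^ie''$ with $e'<2^i$ and $e''<2^u$. Then
$\iota^{(c)}(y^{[e]})\in\Zs\,y^{[e'']}$, and this element has degree
below $r+2^u=2^{u+1}$. The claim follows.

By~\eqref{eq:cluster}, the given samples of $f$ are the first $2^{u+1}$
samples of the elements $g_c$, and the required ones are their first
$2^{u+2}$ samples. For each of the $2^i$ values of $c$, we therefore
apply $\PT_{u+1}^{-1}$, pad with zeros, and apply $\PT_{u+2}$. This
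takes $O(2^iu2^u)=O(u2^s)$ $\R$-operations in total.
\end{proof}

\section{Decomposition of product trees}
\label{sec:decomposition}

In this section we combine the two previous ones. We first connect
$\C[x]$ to the ring $\R$, then evaluate $t$ consecutive levels of a
product tree, and finally evaluate the whole tree.

Let $\omega_M=e^{-2\pi\sqrt{-1}/M}$. For $0\le j<M$, define
$$
\chi_j:\C[x]\to\R,\qquad x\mapsto\omega_M^j\,(1+\eps)^{1/M},
$$
where the root is given by the binomial series. This map sends $x^M-1$
to $\eps$, so it is a homomorphism of $\C[\eps]$-algebras. Applied to
coefficients, it gives a homomorphism $\T_{\C[x]}\to\T_\R$, which we
also call $\chi_j$. It does not increase $\dg$.

\begin{lemma}
\label{lem:conversion}
Suppose that $\cost(\DFT_M)\le\kappa M$. The map
$G\mapsto(\chi_j(G))_{0\le j<M}$ is a bijection from the polynomials of
degree below $rM$ to $\R^M$. The map and its inverse cost
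$O(rM(r+\kappa))$.
\end{lemma}
\begin{proof}
Write $G=\sum_{\ell<M}x^\ell G_\ell(x^M)$ with $\deg G_\ell<r$. Then
$$
\chi_j(G)=\sum_{\ell<M}\omega_M^{j\ell}\,H_\ell,\qquad
H_\ell=(1+\eps)^{\ell/M}\,G_\ell(1+\eps)\in\R .
$$
Each map $G_\ell\mapsto H_\ell$ is an invertible $r\times r$ matrix,
because it is a translation of the variable followed by multiplication
by a unit. It and its inverse cost $O(r^2)$. The remaining step applies
$\DFT_M$ to each of the $r$ coefficients of the powers of $\eps$.
\end{proof}

A \emph{stage} of height $t$, size $m$, and width $w$ is defined like a
product tree of height $t$, except that the inputs are vectors in
$\C[x]^w$ of degree below $m$, and a node of height $h$ carries a matrix
of degree at most $2^hm$. Any $t$ consecutive levels of a product tree
form a disjoint union of stages.

\begin{theorem}
\label{thm:stage}
Let $t\ge2$, and let $a=2^\lambda$ be the least power of two with
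$a\ge2t$. Let $m=a^2M$, and suppose that $\cost(\DFT_M)\le\kappa M$.
Then every stage of height $t$, size $m$, and width $w$ costs
$$
O\big(w^2\,2^tm\,(\kappa+t^2\log^2t)\big).
$$
\end{theorem}
\begin{proof}
We use Section~\ref{sec:lifting} with these values of $a$ and $M$, and
Section~\ref{sec:evaluation} with $r=4a^2$. Then
$$
a=O(t),\qquad r=O(t^2),\qquad u=O(\log t),\qquad rM=4m .
$$
Also $t\le a/2$ and $\lambda\le a/2$, so $t+\lambda\le a$.

\emph{The lifted stage.} A node $v$ of height $h<t$ has
$\deg A_v\le aM\cdot2^ha$, and $2^ha<2^{t+\lambda}\le2^a$. Applying
Theorem~\ref{thm:lift} to each entry, we get a lift $\widetilde A_v$
with
$$
\dg\widetilde A_v\le2^ha,\qquad \wt\widetilde A_v\le3a .
$$
Define $\widetilde N_v\in(\T_{\C[x]})^w$ by $\widetilde N_v=N_v$ at the
leaves and by
\begin{equation}
\label{eq:lifted}
\widetilde N_v=\widetilde N_{v'}\widetilde A_{v'}
+\widetilde N_{v''}\widetilde A_{v''}
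\end{equation}
at the other nodes. Since $\pi$ is a homomorphism,
$\pi(\widetilde N_v)=N_v$. By induction
with~\eqref{eq:degree} and~\eqref{eq:weight}, a node of height $h$
satisfies
\begin{equation}
\label{eq:invariant}
\dg\widetilde N_v<2^ha=2^{h+\lambda},\qquad
\wt\widetilde N_v<a^2+3ah .
\end{equation}
Write the lifted value of the root as
$\sum_{e<2^ta}c_e(x)\,y^{[e]}$, with $c_e\in\C[x]^w$. As $t\le a/2$, we
have $\deg c_e<\frac52a^2M$. We group these coefficients in blocks of
length $a$:
\begin{equation}
\label{eq:group}
G_k=\sum_{e<a}c_{e+ak}\,\pi(y^{[e]}),\qquad 0\le k<2^t .
\end{equation}
For $e<a$, the polynomial $\pi(y^{[e]})$ has degree at most
$M(a(a-1)+\lambda)\le a^2M$. Therefore
\begin{equation}
\label{eq:exact}
\deg G_k<4a^2M=rM .
\end{equation}
If $k_0,\dots,k_{t-1}$ are the binary digits of $k$, then
$y^{[e+ak]}=y^{[e]}\prod_iy_{\lambda+i}^{k_i}$ for $e<a$. Hence the
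output of the stage is
\begin{equation}
\label{eq:output}
N=\sum_{k<2^t}G_k\prod_{i<t}Y_{\lambda+i}^{k_i}.
\end{equation}
The circuit computes $N$ in four steps. It never forms the
$\widetilde N_v$ themselves, only their images under the $\chi_j$.

\emph{Step 1.} For every leaf $v$, compute $\chi_j(N_v)$ for all $j<M$.
There are $w2^t$ polynomials, so by Lemma~\ref{lem:conversion} this
costs $O(w2^tm(t^2+\kappa))$.

\emph{Step 2.} Do the following for each $j<M$. At every node $v$ of
height $h$, compute the first $2^{h+\lambda+1}$ samples of
$\chi_j(\widetilde N_v)$. At a leaf, all samples equal $\chi_j(N_v)$. To
pass from height $h$ to height $h+1$, double the number of samples of
both children by Theorem~\ref{thm:extrapolation}. The theorem applies
with $s=h+\lambda$ because of~\eqref{eq:invariant}. Then
apply~\eqref{eq:lifted} to each sample. This is valid because
$\ev_k\circ\chi_j$ is a homomorphism, and the matrices
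$\ev_k(\chi_j(\widetilde A_v))$ are constants of the circuit.

There are $2^{t-h}$ nodes of height $h$, so each height takes
$O(w^2u\,2^ta)$ $\R$-operations. At the root, apply
$\PT_{t+\lambda}^{-1}$ to the first $2^{t+\lambda}$ samples. This gives
all $\chi_j(c_e)$ with $O(wt\,2^ta)$ $\R$-operations. Finally, compute
all $\chi_j(G_k)$ from~\eqref{eq:group} with $O(w2^ta)$
$\R$-operations. Summed over the $t$ heights and the $M$ values of $j$,
the number of gates is
$$
O\big(M\cdot t\cdot w^2u\,2^ta\cdot ru\big)
=O\big(w^2\,2^tm\,t^2\log^2t\big).
$$

\emph{Step 3.} Recover every $G_k$ from its images $\chi_j(G_k)$.
By~\eqref{eq:exact} and Lemma~\ref{lem:conversion}, the recovery is
exact and costs $O(w2^tm(t^2+\kappa))$.

\emph{Step 4.} Evaluate~\eqref{eq:output} in $t$ rounds. Round $i$,
for $i=0,\dots,t-1$, replaces the current list $G_0,G_1,\dots$ by the
list of the $G_{2k}+Y_{\lambda+i}G_{2k+1}$. By
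Theorem~\ref{thm:lift}, $Y_{\lambda+i}$ is a polynomial of degree
$2^ia^2+1$ in $x^M$. So all polynomials in round $i$ have degree
$O(2^im)$ in $x$. If we separate the exponents of $x$ by their residues
modulo $M$, then a multiplication by $Y_{\lambda+i}$ becomes $M$
products of degree $O(2^ia^2)$. Together these cost
$O(M2^ia^2(i+\lambda))=O(2^imt)$. Round $i$ contains $w2^{t-i-1}$ such
multiplications, so all rounds together cost $O(w2^tm\,t^2)$.

Adding the costs of the four steps proves the theorem.
\end{proof}

\mypar{Discussion} The long DFTs occur only in Steps 1 and 3, where the
data have their original size up to a constant factor. In Step 2 the
data are larger by a factor $a=O(t)$. This is the price of postponing
the carries. It is linear in $t$, and not exponential, because each
$A_v$ is lifted afresh and so adds only $3a$ to the weight.
Theorem~\ref{thm:extrapolation} ensures that each level costs only
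$O(\log^2t)$ per entry of the enlarged data. If we used ordinary digits,
that is, powers of a monomial in place of the $y^{[e]}$, each level
would need DFTs of length up to $2^ta$, and we would not obtain the
square root in the next theorem.

\begin{theorem}
\label{thm:tree}
Let $\kappa\ge2$, and suppose that $\cost(\DFT_M)\le\kappa M$ for every
power of two $M\le2^L$. Then every product tree of height $L$ and width
$w$ costs
$$
O\big(w^2\,2^LL\,\sqrt\kappa\,\log\kappa\big).
$$
\end{theorem}
\begin{proof}
Let $t=\max\{2,\lceil\sqrt\kappa/\log\kappa\rceil\}$, and let
$a=2^\lambda$ be as in Theorem~\ref{thm:stage}. If $L\le2\lambda$, put
$h_0=L$. Otherwise, let $h_0$ be the least integer with
$h_0\ge2\lambda$ and $h_0\equiv L\pmod t$. In both cases $h_0\le L$ and
$h_0=O(t)$.

We compute the nodes of height up to $h_0$ directly
from~\eqref{eq:tree}. This costs $O(w^22^Lh_0^2)=O(w^22^LLt)$.

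The remaining levels form at most $L/t$ layers of $t$ levels each. The
layer that starts at height $h$ consists of $2^{L-h-t}$ stages of size
$m=2^h$. Since $h\ge2\lambda$, the number $M=m/a^2$ is a power of two,
and $M\le2^L$. By Theorem~\ref{thm:stage}, the layer costs
$O(w^22^L(\kappa+t^2\log^2t))$. The total is
$$
O\Big(w^2\,2^LL\,\Big(\frac{\kappa}{t}+t\log^2t\Big)\Big),
$$
and both terms in the inner parentheses are
$O(\sqrt\kappa\log\kappa)$.
\end{proof}

\section{Fast Signal Transforms}
\label{sec:transforms}

We now return to polynomial transforms.

\subsection{General bound}

\begin{theorem}
\label{thm:main}
Let $n\ge2$ and $\kappa\ge2$, and suppose that
$\cost(\DFT_M)\le\kappa M$ for every power of two $M\le2n$. For every
basis $b$ of width $w$ and every list $\alpha$ of $n$ distinct complex
points,
$$
\cost(\PT_{b,\alpha})=O\big(w^2\,n\log n\cdot\sqrt\kappa\,\log\kappa\big).
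$$
If $b$ satisfies a recurrence of order $w$, then the same bound holds
for $\PT_{b,\alpha}^{-1}$. The implied constant is absolute.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reduction} and Theorem~\ref{thm:tree}, the bound holds
for $B_b$, $V_\alpha$, and $V_\alpha^{-1}$. The first claim follows
from~\eqref{eq:VB}. For the second, it remains to bound the cost of
$B_b^{-1}$. We do this in Appendix~\ref{sec:inverse}.
\end{proof}

\subsection{Explicit bounds}

The Cooley--Tukey FFT allows $\kappa=O(\log n)$. A smaller value is
provided by the following result. It is the upper bound
of~\cite[Theorem~1.1]{OAI-exp} for cyclic groups, which we take in the
form reported in~\cite[Section~1.1]{Tomar}. It is unconditional, and its
gates are the same as ours.

\begin{theorem}[\cite{OAI-exp}]
\label{thm:openai}
For every $\delta>0$ there is a constant $c_\delta$ such that
$\cost(\DFT_M)\le c_\delta M(1+\log M)^{1/2+\delta}$ for all $M\ge1$.
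\end{theorem}

\begin{corollary}
\label{cor:main}
Fix $w$ and $\delta>0$. For every basis $b$ of width $w$ and every list
$\alpha$ of $n$ distinct complex points,
$$
\cost(\PT_{b,\alpha})=O\big(n\log^{5/4+\delta}n\big).
$$
With the Cooley--Tukey FFT alone, the cost is
$O(n\log^{3/2}n\,\log\log n)$. Both bounds hold for
$\PT_{b,\alpha}^{-1}$ if $b$ satisfies a recurrence of order $w$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\kappa=O(\log^{1/2+\delta}n)$ and
with $\kappa=O(\log n)$, respectively.
\end{proof}

The first bound of this corollary, and its uses below, are the only
places where we rely on Theorem~\ref{thm:openai}.

\begin{example}
\label{ex:orthogonal}
\end{example}
Corollary~\ref{cor:main} covers every orthogonal polynomial transform on
the real line and its inverse, at the Gauss nodes or at any other
points. In particular, it covers the discrete Legendre, Jacobi, Hermite,
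and Laguerre transforms. The eigenvector matrix of an irreducible real
symmetric tridiagonal matrix is such a transform, up to transposition
and diagonal scaling. It can therefore be applied and inverted with
$O(n\log^{5/4+\delta}n)$ operations.

\begin{example}
\label{ex:cauchy}
\end{example}
The monomial basis gives the same bound for evaluation and interpolation
at any $n$ fixed points. It also holds for every $n\times n$ Cauchy
matrix $[1/(z_i-\alpha_k)]_{i,k}$. Indeed, the numerator of
$\sum_kc_k/(x-\alpha_k)$ is~\eqref{eq:lincomb} with $g_k=x-\alpha_k$. We
evaluate it at the $z_i$ and divide by the constants
$\prod_k(z_i-\alpha_k)$.

\section{Conclusion}

Every orthogonal polynomial transform, at any points, can be computed
and inverted exactly with $O(n\log^{5/4+\delta}n)$ operations. This
answers the question of~\cite{SKP} about the $O(n\log^2n)$ bound for the
whole class. The improvement does not come only from faster DFTs: with
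any DFT algorithm, Theorem~\ref{thm:main} replaces its cost per entry by
roughly the square root of that cost. The construction needs no
structure in the points or in the recurrence, since both enter only
through the constants $\ev_k(\chi_j(\widetilde A_v))$ and a few fixed
multipliers.

\mypar{Future work} Whether $n(\log n)^{1+o(1)}$ operations suffice
remains open. The preprint~\cite{OAI-exp} also states a lower bound
$\Omega(n\sqrt{\log n})$ for the DFT. Granting it, the exponent $5/4$
cannot be lowered by inserting a better DFT into
Theorem~\ref{thm:main}. One would have to reduce the redundancy $a$ in
Theorem~\ref{thm:stage}, or find a cheaper way to pass from Step 3 of
one stage to Step 1 of the next. A second question is whether a similar
saving is possible when the points are part of the input. Our method
needs the matrices $A_v$ in advance.

\appendix

\section{The inverse base change}
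\label{sec:inverse}

We complete the proof of Theorem~\ref{thm:main} by bounding
$\cost(B_b^{-1})$ when $b$ satisfies~\eqref{eq:recurrence}. The argument
is a Christoffel--Darboux identity. For three-term recurrences, a
similar reduction to a transposed base change and a Hankel matrix
appears in~\cite{BSS-orth}.

Rescaling the $p_\ell$ costs $n$ gates, so we may assume that they are
monic. Then $p_0=1$ and $h_{\ell,\ell+1}=1$. Set $h_{\ell,j}=0$ for
$j\le\ell-w$. Put $p_n=xp_{n-1}$ and $h_{n-1,j}=0$ for $j\le n-1$. With
these conventions,
$$
x\,p_\ell(x)=p_{\ell+1}(x)+\sum_{j=0}^{\ell}h_{\ell,j}\,p_j(x),
\qquad 0\le\ell<n .
$$
Define $q_{n-1}=1$ and, for $j=n-1,\dots,0$,
\begin{equation}
\label{eq:dual}
q_{j-1}(z)=z\,q_j(z)-\sum_{\ell=j}^{n-1}h_{\ell,j}\,q_\ell(z).
\end{equation}
Only the terms with $\ell\le j+w-1$ contribute. Hence the list
$q_{n-1},\dots,q_0$ satisfies a recurrence of order $w$. Let $Q$ be the
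matrix whose $\ell$-th column holds the coefficients of $q_\ell$. Up to
the order of its columns, $Q$ is the base change matrix of that list. By
Lemma~\ref{lem:reduction}, Theorem~\ref{thm:tree}, and transposition,
$Q^T$ obeys the bound of Theorem~\ref{thm:main}.

Let $K(x,z)=\sum_{\ell<n}p_\ell(x)q_\ell(z)$. Expanding $xp_\ell$ and
collecting the coefficient of each $p_j$ gives
\begin{align*}
xK(x,z)
&=p_n(x)-q_{-1}(z)+\sum_{j=0}^{n-1}p_j(x)
\Big(q_{j-1}(z)+\sum_{\ell=j}^{n-1}h_{\ell,j}q_\ell(z)\Big)\\
&=p_n(x)-q_{-1}(z)+zK(x,z),
\end{align*}
where the last step is~\eqref{eq:dual}. Setting $z=x$ shows that
$q_{-1}=p_n$. Thus
$$
K(x,z)=\frac{p_n(x)-p_n(z)}{x-z}.
$$
Write $p_n=\sum_i\gamma_ix^i$, with $\gamma_n=1$ and $\gamma_i=0$ for
$i>n$. Comparing the coefficients of $x^iz^j$ yields
$$
B_b\,Q^T=H,\qquad H=[\gamma_{i+j+1}]_{0\le i,j<n}.
$$
Reversing the columns of $H$ gives a triangular Toeplitz matrix with
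unit diagonal. The inverse of that matrix is again triangular Toeplitz,
so $H^{-1}$ is applied by one polynomial product and a permutation, at
cost $O(n\log n)$. Since $B_b^{-1}=Q^TH^{-1}$, the bound of
Theorem~\ref{thm:main} holds for $B_b^{-1}$, and hence for
$\PT_{b,\alpha}^{-1}=B_b^{-1}V_\alpha^{-1}$.

\end{document}
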